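# SCALING LIMITS FOR PASSAGE TIMES THROUGH HEAVY-TAILED RANDOM GRAINS

Claude

*Autonomous unpublished manuscript*

Balls with random volumes are scattered in $\mathbb R^d$, $d\ge2$, according to a Poisson process, and a traveler pays only for the distance covered outside the balls. We assume that the time constant is positive and that the volumes have a regularly varying tail of exponent $\gamma>1$. For $\gamma<(3d+1)/(2d)$ we find the exact order of the fluctuations of passage times and geodesics. For $\gamma$ below a threshold $\gamma_0(d)>1$ we prove that the centered and rescaled passage times converge as a random field, jointly with the geodesics. The limit is self-similar and non-Gaussian, and depends only on $d$ and $\gamma$. It is the value of a Poisson variational problem from which a divergent term has been subtracted.

## 1. Introduction

Kaj, Leskelä, Norros and Schmidt [16] found the scaling limits of the mass generated by Poisson grains with heavy-tailed volumes, a basic model of spatial long-range dependence. Their theory has since been extended to local nonlinear functionals such as the covered volume [8, 20]. This paper concerns transport through the same medium. The passage time between two points is a minimum over all paths, so it is neither linear nor local.

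Finding the order and the limit law of its fluctuations is the central problem of first-passage percolation. For isotropic media with finite range of dependence, the best general result is an upper bound $t^{1/2-\varepsilon}$ at distance $t$ [2, 4]. For directed planar models with weights of tail exponent $\alpha<2$, limits are known [6, 15], because the largest weights carry the whole passage time. The growth rate at the critical exponent was determined in [3, 12]. Above the critical exponent, small weights determine the leading order, while large ones should determine the fluctuations. Exponents for this regime were predicted in [10, 22], and its rigorous analysis is described as open in [12].

We treat this regime for the undirected grain model in every dimension. Theorem 1 establishes the predicted exponents whenever the fluctuation exponent exceeds $1/2$. Theorem 2, the main result, gives the full scaling limit for $1<\gamma<\gamma_0(d)$. We know of no earlier limit law for an isotropic first-passage model with positive time constant in any dimension $d\geq 2$. Our $\gamma_0(d)$ is not explicit, and convergence for larger $\gamma$ remains open.

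The main step is to show that, as the scale grows, the small grains are forgotten at a geometric rate that does not depend on $\gamma$. The idea of narrowing the optimal comparison between two metrics comes from Gwynne and Miller [14]; see also [11]. Forcing patterns onto geodesics goes back to van den Berg and Kesten [5]. Our preliminary estimates build on the concentration methods of [1, 17, 21] and count chains of points in the spirit of [7]. Inductions on scales for isotropic models also appear in [2, 4].

Section 2 sets up the model, and Section 3 explains the scaling and states the theorems. Section 4 describes the limit. All proofs are collected in Section 5.

## 2. Passage times in the random grain model

**2.1. The metric.** The grains are closed balls whose centers form a Poisson process of density $\lambda$ in $\mathbb R^d$. Their volumes are independent copies of a random variable whose tail is regularly varying with exponent $\gamma>1$. Let $\bar\nu(r)$ be the mean number per unit volume of grains with diameter larger than $r$. Then $\bar\nu$ is regularly varying with index $-\alpha$, where $\alpha=\gamma d$.

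The *cost* of a polygonal path is the length of its part outside the grains. The passage time $T(x,y)$ is the infimum of the costs of paths from $x$ to $y$. Gouéré and Théret ([13], Theorems 1 and 2) show that $T(0,x)/|x|\to\mu\in[0,1]$ almost surely and in $L^1$ as $|x|\to\infty$. They also show that $\mu>0$ if and only if $\lambda<\hat\lambda_c$, where $\hat\lambda_c>0$ is the critical density for the grains to cross large annuli. Their hypothesis $\int\bar\nu(r)^{1/d}dr<\infty$ holds here.

We assume throughout that $\mu>0$. Paths of bounded cost from a given point then stay in a bounded set, which meets finitely many grains. Hence minimizing paths, called *geodesics*, exist.

**2.2. Natural units.** Put $m=d-1$ and

$$\chi=\frac{d+1}{2\alpha-d+1},\qquad \xi=\frac{1+\chi}2. \tag{1}$$

We assume $\gamma<(3d+1)/(2d)$, so that $1/2<\chi<1$. By the smooth variation theorem [9], there is a function $\ell=\ell(r)$ with $r\ell'(r)/\ell(r)\to1/\chi$ such that

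$$\bar\nu(r)\,\ell\, b^m\to1\quad\text{as }r\to\infty,\qquad\text{where } b=b(r)=(r\ell(r))^{1/2}. \tag{2}$$

Fix $\vartheta\in(0,1)$ with $1/\chi<2-\vartheta$, choosing $\vartheta=1/2$ whenever $\chi>2/3$. By the choice of $\ell$ and Potter's bounds [9], for large $r$ and all $n\ge1$,

$$n\le \ell(nr)/\ell(r)\le n^{2-\vartheta},\qquad \bar\nu(nr)\,\ell\, b^m\le 2n^{-d}. \tag{3}$$

At *scale* $r$, we say that the point $(s\ell,xb)\in\mathbb R\times\mathbb R^m$ has *time* $s$ and *position* $x$, and that a grain of diameter $wr$ has *weight* $w$. In these coordinates the grains converge, as $r\to\infty$, to a Poisson process $\Pi$ on $\mathbb R\times\mathbb R^m\times(0,\infty)$ with intensity $ds\,dx\,\alpha w^{-\alpha-1}dw$.

**2.3. Two tools.** The multivariate Mecke formula [18] computes the mean of a sum over tuples of distinct Poisson points: one adds the tuple to the configuration and integrates against the intensity.

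We also use the following consequence of Talagrand's convex distance inequality ([21], Theorem 4.1.1). Let $A,A'$ be events in a product space. Suppose that for each $\omega\in A$ there is a set of at most $n$ coordinates such that every $\omega'\in A'$ differs from $\omega$ in at least $k$ of them. Then

$$\mathrm P(A)\,\mathrm P(A')\le e^{-k^2/(4n)}. \tag{4}$$

## 3. Scaling and main results

**3.1. The competition between gain and detour.** On a journey of length $\ell$, a grain of diameter $r$ saves a distance $r$, while a sideways detour of size $b$ adds a distance of order $b^2/\ell$. Relation (2) says that about one grain of diameter $r$ is worth visiting. This suggests fluctuations of order $r\approx\ell^\chi$ and detours of order $b\approx\ell^\xi$. For $s<t$ and $x,y\in\mathbb R^m$, we therefore define

$$\mathcal L^{(r)}(s,x;t,y)=\frac{\mu(t-s)\ell-T\big((s\ell,xb),(t\ell,yb)\big)}{\mu r}. \tag{5}$$

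If only the grains of weight above $\delta$ were present, the natural limit would be

$$\mathcal L_\delta(s,x;t,y)=\sup\left\{\sum_{i=1}^k w_i-\sum_{i=0}^{k}\frac{|x_{i+1}-x_i|^2}{2(s_{i+1}-s_i)}\right\}. \tag{6}$$

Here $(s_0,x_0)=(s,x)$ and $(s_{k+1},x_{k+1})=(t,y)$. The supremum is over $k\ge0$ and points $(s_i,x_i,w_i)\in\Pi$ with $s<s_1<\dots<s_k<t$ and $w_i>\delta$.

Because $\alpha>d$, this quantity diverges as $\delta\to0$. Moreover, grains of comparable sizes compete for the path at every scale. The problem is to show that the small grains nevertheless contribute only a deterministic term.

**3.2. Main results.** Let $\Gamma_r$ be any geodesic from $0$ to $\ell e_1$, viewed as a compact set in the time and position coordinates of scale $r$.

**THEOREM 1.** *Let $d\ge2$, $1<\gamma<(3d+1)/(2d)$ and $\mu>0$. The following hold as $r\to\infty$.*

(i) *The variables $\mathcal L^{(r)}(0,0;1,0)$ are tight. There is $c>0$ such that, for all large $u$,*
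$$\liminf_{r\to\infty} \mathrm P\big(\mathcal L^{(r)}(0,0;1,0)>u\big)\ge cu^{-(\alpha-m/2)}.$$

(ii) *The variables $\max\{|x|:(s,x)\in\Gamma_r\}$ are tight. They exceed any fixed level with probability bounded away from zero.*

**THEOREM 2.** *For every $d\ge2$ there is $\gamma_0(d)>1$ such that the following hold whenever $1<\gamma<\gamma_0(d)$ and $\mu>0$.*

(i) *There is a constant $c_{\alpha,d}\in(0,\infty)$ such that, for each $s<t$, the limit*
$$\mathcal L(s,x;t,y)=\lim_{\delta\to0}\Big(\mathcal L_\delta(s,x;t,y)-c_{\alpha,d}\,\delta^{1-1/\chi}(t-s)\Big) \tag{7}$$
*exists in probability, locally uniformly in $(x,y)$.*

(ii) *As $r\to\infty$, $\mathcal L^{(r)}\to\mathcal L$ in distribution, locally uniformly in $(x,y)$ and jointly for any finite set of pairs $s<t$.*

(iii) *Jointly with* (ii), *$\Gamma_r$ converges in distribution in the Hausdorff metric to the graph of a continuous function $\pi:[0,1]\to\mathbb R^m$. For each $t\in(0,1)$, almost surely $\pi(t)$ is the unique maximizer of $y\mapsto\mathcal L(0,0;t,y)+\mathcal L(t,y;1,0)$.*

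## 4. Properties of the limit

The law of $\mathcal L$ depends neither on $\lambda$ nor on any feature of the volume distribution other than $\gamma$. Like the stable small-grain limit of [16], it is built from a Poisson process of weighted points by removing a divergent deterministic term. Here the weights are optimized along paths instead of being summed.

**PROPOSITION 1.** *Under the assumptions of Theorem 2:*

(i) *The fields $\mathcal L(s,\cdot\,;t,\cdot)$ belonging to disjoint intervals $(s,t)$ are independent. For fixed $s<t<t'$ and $x,z$, almost surely*
$$\mathcal L(s,x;t',z)=\max_y\big(\mathcal L(s,x;t,y)+\mathcal L(t,y;t',z)\big).$$

(ii) *$\mathcal L$ is stationary. For $\theta>0$ and $v\in\mathbb R^m$, we have as random fields*
$$\mathcal L(\theta s,\theta^\xi x;\theta t,\theta^\xi y)\overset{d}{=}\theta^\chi\mathcal L(s,x;t,y),$$
$$\mathcal L(s,x+sv;t,y+tv)\overset{d}{=}\mathcal L(s,x;t,y)-v\cdot(y-x)-\tfrac12|v|^2(t-s).$$

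(iii) *$\mathrm P(\mathcal L(0,0;1,0)\ge u)\ge cu^{-(\alpha-m/2)}$ for large $u$.*

In particular, the one-point law is neither Gaussian nor Tracy–Widom.

## 5. Proofs

A constant is *universal* if it depends only on $d$ and $\vartheta$. We write $c,C$ for universal constants, and $C'$ for constants that may also depend on $\lambda$ and the volume distribution. How large $r$ must be may always depend on the model. This distinction is essential, because $\gamma_0$ is chosen last.

Given a *cutoff* $a\ge0$, let $T_r$ be the passage time when only the grains with diameters in $(a,r]$ are kept. Thus $T\le T_\infty\le T_r$ and $T_r(x,y)\le|x-y|$. For $a=0$ we have $T_\infty=T$.

Write $\operatorname{exc}(x,z,y)=|x-z|+|z-y|-|x-y|$. Pythagoras' theorem gives

$$\operatorname{exc}(x,z,y)\ge\frac{\operatorname{dist}(z,[x,y])^2}{|x-z|+|z-y|}. \tag{8}$$

Let $e$ be the direction of $y-x$. If $|z-x|\le R$ and $\operatorname{exc}(x,z,y)\le h$, then $|z-x|-(z-x)\cdot e\le h$. The component of $z-x$ orthogonal to $e$ then has length at most $(2Rh)^{1/2}$. Hence

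$$\big|\{z:|z-x|\le R,\ \operatorname{exc}(x,z,y)\le h\}\big|\le CR(Rh)^{m/2}. \tag{9}$$

Sections 5.1–5.4 give estimates with universal constants, and Section 5.5 deduces Theorem 1. Sections 5.6 and 5.7 compare media with different cutoffs. Section 5.8 proves Theorem 2 and Proposition 1.

### 5.1. Averaging of errors

Below, med denotes the smallest median.

**LEMMA 1.** *There is $C_0=C_0(d)\ge2$ with the following property. Let $0<h\le l\le t/4$, $\kappa\in(0,1]$, $N\geq 1$ and $R\le l/(4\sqrt d)$. Let $Z\subset Z'=[-s,s]\times[-w,w]^m$ be boxes with $0,3te_1\in Z$. Let $\Theta\ge\max(2,s/l,w/\sqrt{lh})$ and $\eta\le\Theta^{-C_0}$. Suppose that with probability at least $1-\eta$:*

(a) *$|T_R(x,y)-\kappa|x-y||\le\kappa h$ for all $x,y\in Z'$ with $|x-y|\le l$;*

(b) *all $x,y\in Z$ with $|x-y|\le3t$ are joined by a $T_R$-geodesic that lies in $Z'$ and is covered by $N$ balls of radius $l$.*

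*Put $E=\kappa h(N\log(1/\eta))^{1/2}$ and $\kappa'=\operatorname{med}T_R(0,te_1)/t$. Then $|\kappa'-\kappa|\,l\le CE$. Moreover, with probability at least $1-\sqrt\eta$,*
$$|T_R(x,y)-\kappa'|x-y||\le CE\qquad\text{for all }x,y\in Z\text{ with }|x-y|\le t.$$

*Proof.* Let $\Omega$ be the event that (a) and (b) hold, and let $g(v)=\operatorname{med}T_R(0,ve_1)$. By (a), $|g(v)-\kappa v|\le\kappa h$ for $v\le l$.

Partition space into cubes of side $l/(4\sqrt d)$, and regard the grains centered in a cube as one coordinate. These grains lie in the concentric cube of twice the side. Take $\omega,\omega'\in\Omega$, and follow the geodesic in (b) from $0$ to $ve_1$ in $\omega$. It meets at most $CN$ doubled cubes.

Whenever it enters a doubled cube whose coordinate differs in $\omega'$, replace the portion up to its last visit to that cube by an $\omega'$-geodesic. By (a), each replacement raises the cost by at most $2\kappa h$. Thus (4) and isotropy give

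$$\mathrm P\big(|T_R(x,y)-g(|x-y|)|>CE\big)\le3\eta\qquad\text{whenever }|x-y|\le3t. \tag{10}$$

The triangle inequality now shows that any four points with mutual distances at most $3t$ satisfy

$$g(|x_0-x_3|)\le\sum_{i=1}^3g(|x_i-x_{i-1}|)+CE. \tag{11}$$

Take a grid in $Z'$ with spacing $cl/\Theta$ along $e_1$ and spacing $c\sqrt{lh}$ in the other directions. It has at most $\Theta^C$ points. A segment $[x,z]\subset Z'$ of length $l/2$ makes an angle with $e_1$ whose sine is at most $C\Theta\sqrt{h/l}$. For small $c$, the grid point $x'$ nearest to its midpoint is therefore within $l/2$ of both ends and satisfies $\operatorname{exc}(x,x',z)\le h$.

Let $\Omega_1\subset\Omega$ be the event that, in addition, no grid pair at distance at most $3t$ has the deviation in (10). For large $C_0$ we have $\mathrm P(\Omega_1)\ge1-\sqrt\eta$.

We claim that on $\Omega_1$,

$$T_R(x,y)\ge g(|x-y|)-CE \tag{12}$$

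whenever $|x-y|\le2t$ and some geodesic from $x$ to $y$ lies in $Z'$. For $|x-y|\le l$ this follows from (a). Otherwise let $z$ be the first point of the geodesic at distance $l/2$ from $x$, and $z'$ the last point at distance $l/2$ from $y$. Let $x',y'$ be the grid points attached to $[x,z]$ and $[y,z']$. Joining $x'$ to $z$ and $z'$ to $y'$, and using (a), gives

$$T_R(x',y')\le T_R(x,y)-\kappa|x-x'|-\kappa|y-y'|+6\kappa h.$$

Now (11) gives (12).

Next let $v+v'\le2t$. A geodesic from $0$ to $(v+v')e_1$ contains an initial arc and a final arc that do not overlap and have displacements $v$ and $v'$. Therefore (10)–(12) give

$$|g(v+v')-g(v)-g(v')|\le CE.$$

Let $f(v)=g(v)-vg(2t)/(2t)$ on $[0,2t]$. For $v\le t$ we have $2|f(v)|\le\sup|f|+CE$. For $v\ge t$ we have $|f(v)|\le|f(2t-v)|+CE$. Hence $\sup|f|\le CE$, and so $|g(v)-\kappa'v|\le CE$ on $[0,2t]$. This proves the bound on $\kappa'-\kappa$. Together with (12), it also proves the lower bound on $T_R$.

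For the upper bound, choose $z,z'$ on the segment $[x,y]$ instead. Then $|x-x'|+|x'-y'|+|y'-y|\le|x-y|+2h$, and it suffices to travel through $x'$ and $y'$. □

### 5.2. A rough bound

**LEMMA 2.** *Let $R$ and $t/R$ be large, and let $3\le\rho\le\exp\sqrt{t/R}$. Put $\kappa'=\operatorname{med}T_R(0,te_1)/t$. For every cutoff, with probability at least $1-1/\rho$,*
$$|T_R(x,y)-\kappa'|x-y||\le C'\big(Rt\log(\rho t/R)\big)^{1/2}$$
*for all $x,y\in[-\rho t,\rho t]^d$ with $|x-y|\le t$.*

*Proof.* Call a lattice cube of side $R$ good if its $T_R$-distance to the boundary of the concentric cube of side $3R$ is at least $\mu R/2$. These events have a bounded range of dependence. Since $T_R\ge T$ and $T$ is 1-Lipschitz, the convergence $T(0,x)/|x|\to\mu$ shows that their probability tends to one as $R\to\infty$, uniformly in the cutoff.

Counting lattice animals gives the following, with probability at least $1-e^{-n}$. Every connected set of $n$ cubes containing a given cube includes $cn$ good cubes with disjoint triples. A path meeting these cubes costs at least $(cn-1)\mu R/2$.

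Thus, outside an event of probability $(C\rho t/R)^de^{-t/R}$, every path of cost at most $3t$ that starts in $[-\rho t,\rho t]^d$ meets at most $C't/R$ cubes. Apply Lemma 1 with $h=l=4\sqrt dR$, $\kappa=1$, $N=C't/R$, $\Theta=C'\rho t/R$ and $\eta=\Theta^{-C_0}$. Condition (a) is trivial. □

For large $t$ we have $\kappa'\ge\mu/2$ for every cutoff, because $T_R\ge T$.

When $a=0$, moreover, $\kappa'\to\mu$ as $R,t\to\infty$. Indeed, $T_R\le T_{R'}$ for $R\ge R'$. By subadditivity, the time constant of $T_{R'}$ is at most $\mathrm ET_{R'}(0,t'e_1)/t'$. This tends to $\mu$ as first $R'$ and then $t'$ tend to infinity.

### 5.3. A sharp bound with universal constants

Put

$$Z(r,\rho)=[-\rho\ell,\rho\ell]\times[-\rho b,\rho b]^m,\qquad \mu_r=\operatorname{med}T_r(0,\ell e_1)/\ell.$$

Set $\sigma=1/(8(d+1))$, $K=4/\vartheta$ and $B=K/\sigma$. Let $\mathsf H(r,\rho)$ be the statement that, with probability at least $1-1/\rho$,

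$$|T_r(x,y)/\mu_r-|x-y||\le r\log^B\rho\qquad\text{for all }x,y\in Z(r,\rho)\text{ with }|x-y|\le\ell.$$

**LEMMA 3.** *There are a universal $\rho_*$ and a model-dependent $r_*$ with the following property. If $a=0$ or $a\ge r_*$, then $\mathsf H(r,\rho)$ holds for all $r\ge r_*$ and $\rho\ge\rho_*$. Moreover, $|\mu_{r'}/\mu_r-1|\le Cr/\ell(r)$ for $r_*\le r\le r'\le2r$.*

*Proof.* Write $L=\ell/r$ and $u=\log\rho$. Let $r$ be large.

*Step 1: large $\rho$.* Suppose that $u^B\ge L^{1/2+\sigma}$. If $u\ge L^\sigma$, then $ru^B\ge rL^2\ge2\ell/\mu$, and $\mathsf H(r,\rho)$ is trivial. Otherwise it follows from Lemma 2 with $R=r$ and $t=\ell$.

*Step 2: the recursion.* Suppose that $u^B<L^{1/2+\sigma}$ and $\rho\ge\rho_*$. Take $n\in[u^K,2u^K]$ and $r_0=r/n$. Write $\ell_0,b_0,T_0,\mu_0$ for the quantities attached to $r_0$, and put $N=\ell/\ell_0$. Then $n\le L^\sigma\le\sqrt r$ and $n\le N\le n^{2-\vartheta}$.

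Assume $\mathsf H(r_0,\rho')$ for all $\rho'\ge\rho^3$. If $a>0$, assume also that $\mu_0\ge1/2$. We prove $\mathsf H(r,\rho)$.

Let $\rho'$ run through $\rho^3,2\rho^3,4\rho^3,\dots$, up to the first value $\bar\rho$ with $\bar\rho b_0\ge10\rho\ell$. For each $\rho'$ put

$$v=(C_0+1)\log\rho',\qquad h=r_0v^B,\qquad k=\lceil v^{B-8K}\rceil .$$

Since $v\le C(u+\log L)$, we have $v^B\le CL^{1/2+\sigma}$, and so $kh\le Cr_0L^{1-2\sigma}$. Also $\ell_0/r_0\ge L^{1-\sigma}$. For large $\rho_*$ it follows that

$$4rk\le h,\qquad kh\le CL^{-\sigma}\ell_0. \tag{13}$$

Call a grain *new* if its diameter lies in $(r_0,r]$. Consider the following events, for all values of $\rho'$.

(E1) $|T_0(x,y)/\mu_0-|x-y||\le h$ for all $x,y\in Z(r_0,\rho')$ with $|x-y|\le\ell_0$.

(E2) $T_0(x,y)\le4\mu_0r$ for all $x,y\in Z(r_0,\bar\rho)$ with $|x-y|\le r$.

(E3) There are no $k$ distinct new grains with centers $c_1,\dots,c_k\in Z(r_0,2\rho')$ such that $|c_1-c_k|\le2\ell_0$ and $\operatorname{exc}(c_i,c_{i+1},c_k)\le6h$ for all $i\le k-2$.

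By $\mathsf H(r_0,e^v)$, (E1) fails with probability at most $e^{-v}$.

If $a>0$, (E2) is automatic. If $a=0$, use $T_0\le T_{\sqrt r}$ and Lemma 2 with $R=\sqrt r$, $t=r$ and $(\bar\rho L)^{C_0+1}$ in place of $\rho$. The error there is $o(r)$, while $\kappa'\to\mu\le2\mu_0$. Thus (E2) fails with probability at most $\bar\rho^{-C_0-1}$.

A tuple in (E3) satisfies $\sum_{i\le k-2}|c_{i+1}-c_i|\le2\ell_0+6kh\le3\ell_0$. Weight it by $\exp(3k-(k/\ell_0)\sum_{i\le k-2}|c_{i+1}-c_i|)$, which is at least one. Integrate out $c_{k-1},\dots,c_2$ in turn, using (9). The expected number of tuples is then at most

$$(C\rho')^{2d}e^{3k}\Big(C\bar\nu(r_0)h^{m/2}(\ell_0/k)^{1+m/2}\Big)^{k-2}\le(C\rho')^{2d}e^{3k}\big(Cv^{-B/2}\big)^{k-2}\le e^{-v}.$$

Consequently all the events hold with probability at least $1-\eta$, where $\eta=\rho^{-3C_0}$. We work on their intersection.

Consider a $T_r$-geodesic in $Z(r_0,\rho')$ that stays within $\ell_0/2$ of its start. Stop it as soon as it has met $k$ new grains, if this happens. Replacing its crossings of new grains with the help of (E2) shows, by (13) and (E1), that any two of its points satisfy

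$$-2h\le T_r(x,y)/\mu_0-|x-y|\le h. \tag{14}$$

If it had met $k$ new grains, their centers would violate (E3). So the whole geodesic meets fewer than $k$ new grains and satisfies (14).

Now let $x,y\in Z(r,\rho)$ with $|x-y|\le3\ell$, and consider a $T_r$-geodesic from $x$ to $y$. We have $Z(r,\rho)\subset Z(r_0,N\rho)$ and $N\le\rho^{1/10}$. By (E1), the cost of the geodesic is at most $\mu_0(|x-y|+4Nh)\le4\mu_0\ell$.

Cut an initial arc lying in $Z(r_0,\rho')$ at successive displacements $\ell_0/2$. By (14) there are at most $17N$ pieces, and the arc stays within $5\ell$ of $x$. Hence the geodesic lies in $Z(r_0,\bar\rho)$.

Take the smallest $\rho'$ for which it lies in $Z(r_0,\rho')$. By (14), all its points $z$ have $\operatorname{exc}(x,z,y)\le CNh$. If $\rho'>\rho^3$, some $z$ is at distance at least $\rho'b_0/4$ from $[x,y]$. Then (8) gives $c\rho'^2/N\le CNv^B$, which is false for large $\rho_*$. Thus the geodesic lies in $Z(r_0,\rho^3)$. The same argument applies to $T_0$-geodesics.

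From now on take $\rho'=\rho^3$. Since $N\le4u^{2K}$, (E2) gives

$$0\le T_0(x,y)-T_r(x,y)\le C\mu_0rNk\le C\mu_0ru^{B-1}.$$

Apply Lemma 1 to $T_0$, with $l=\ell_0$, $t=\ell$, $\kappa=\mu_0$, $Z=Z(r,\rho)$, $Z'=Z(r_0,\rho^3)$ and $\Theta=\rho^3$. Because $\sqrt N/n\le u^{-2}$, its error $E$ is also at most $C\mu_0ru^{B-1}$. Hence, with probability at least $1-1/\rho$,

$$|T_r(x,y)-\kappa'|x-y||\le C\mu_0ru^{B-1}$$

for all pairs in $\mathsf H(r,\rho)$. Taking the median allows us to replace $\kappa'$ by $\mu_r$, and gives

$$|\mu_r/\mu_0-1|\le Cru^{B-1}/\ell_0. \tag{15}$$

The right side is small by (13). This proves $\mathsf H(r,\rho)$ when $\rho_*$ is large.

*Step 3: conclusion.* Let $a=0$. Let $\rho(r)$ be the smallest $\rho_0\ge\rho_*$ such that $\mathsf H(r,\rho)$ holds for all $\rho>\rho_0$. For large $r$, this function is locally bounded, since $\mathsf H(r,\rho)$ is trivial once $ru^B\ge2\ell/\mu$. Steps 1 and 2 give

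$$\rho(r)\le\max\Big(\rho_*,\ \sup_{\sqrt r\le r'\le r/2}\rho(r')^{1/3}\Big).$$

Thus $\rho(r)$ is bounded and tends to $\rho_*$. Once $\rho(r')<\rho_*^3$ for all $r'\ge\sqrt r$, Steps 1 and 2 give $\mathsf H(r,\rho)$ for every $\rho\ge\rho_*$.

Let $a\ge r_*$. For $r\le a$, the metric $T_r$ is Euclidean, so $\mu_r=1$ and $\mathsf H(r,\rho)$ is trivial. Proceed by induction over dyadic ranges of $r$. The hypothesis $\mu_r\ge1/2$ is preserved, because iterating (15) with $\rho=\rho_*$ gives $|\mu_r-1|\le C'a/\ell(a)$.

Finally, apply (15) with $\rho=\rho_*$ to both $r$ and $r'$, using the same $r_0$. This gives the last assertion. □

The function $r/\ell(r)$ is eventually decreasing and has negative index. Summing over dyadic scales shows that $\mu_\infty=\lim_{r\to\infty}\mu_r$ exists, and that for $H\ge1$,

$$|\mu_{Hr}/\mu_r-1|\le C(1+\log H)\,r/\ell,\qquad|\mu_\infty/\mu_r-1|\le C'r/\ell. \tag{16}$$

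For $a=0$ we have $\mu_\infty=\mu$, by the remark after Lemma 2.

Now let $\rho\ge\rho_*$ and $1\le H\le\rho^2$. Lemma 3 at scale $Hr$ and (16) show that, with probability at least $1-1/\rho$,

$$|T_{Hr}(x,y)/\mu_r-|x-y||\le CHr\log^B\rho\quad\text{for all }x,y\in Z(r,\rho)\text{ with }|x-y|\le H\ell. \tag{17}$$

### 5.4. Nearly optimal paths

From now on $r\to\infty$. The cutoff either is zero, or tends to infinity with $a\le r$. Parameters such as $\rho$ and $H$ stay fixed. We write $\bar{\mathrm P}$ for the upper limit of a probability as $r\to\infty$, and "whp" for "with probability tending to one".

**LEMMA 4.** *For $\rho$ above a universal constant, there is an event $\mathcal C(\rho)$ with $\bar{\mathrm P}(\mathcal C(\rho)^c)\le C/\rho$ on which the following holds. Let $x,y\in Z(r,\rho)$ with $|x-y|\le\rho^{1/4}\ell$. Then $|T_\infty(x,y)/\mu_r-|x-y||\le\rho^2r$. Every path from $x$ to $y$ of cost at most $T_\infty(x,y)+\mu_r\rho r$ stays in $Z(r,4\rho)$ and meets no grain of weight above $\rho^2$. If $z$ precedes $z'$ on such a path, then*
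$$|x-z|+|z-z'|+|z'-y|\le|x-y|+\rho^2r. \tag{18}$$

*Proof.* Let $\rho'$ run through $\rho,2\rho,\dots$, up to the first $\bar\rho$ with $\bar\rho b\ge10\rho\ell$. Thus $\bar\rho=O(\sqrt{\ell/r})$.

By (3), the expected number of grains of weight above $\rho'^{3/2}$ that meet $Z(r,\rho')$ is at most $C\rho'^{\,d-3d/2}\le C/\rho'$. Here the grains of diameter above $\rho'b$ are negligible by Karamata's theorem, because $\rho'b/(\rho'^{3/2}r)\to\infty$ uniformly in $\rho'$.

Use (17) with $H=\rho'^{3/2}$. Outside an event of probability $C/\rho$, we obtain two bounds for all $\rho'$ and all $x,y\in Z(r,\rho')$. First, $T_\infty(x,y)\le\mu_r(|x-y|+\rho'^{8/5}r)$. Second, every path from $x$ to $y$ inside $Z(r,\rho')$ costs at least $\mu_r(|x-y|-\rho'^{8/5}r)$.

Since $\bar\rho^{8/5}r=o(\ell)$, a path as in the statement stays within $2\rho^{1/4}\ell$ of $x$. Hence it lies in $Z(r,\bar\rho)$. Take the smallest $\rho'$ for which it lies in $Z(r,\rho')$. If $\rho'\ge8\rho$, it contains a point $z$ at distance at least $\rho'b/4$ from $[x,y]$. Then (8) gives

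$$c\rho'^{7/4}r\le\operatorname{exc}(x,z,y)\le4\rho'^{8/5}r,$$

which is false for large $\rho$. The remaining assertions follow from the bounds for $\rho'=4\rho$. □

Suppose that the time of $y$ exceeds that of $x$ by a fixed positive amount. Then $|x-y|=(y-x)\cdot e_1+O(r)$, and (18) gives

$$|z-z'|\le(z'-z)\cdot e_1+O(r). \tag{19}$$

In particular, the path moves backward in time by at most $o(1)$.

Letting $\rho\to\infty$ after $r\to\infty$ yields a property that we call *locality*. Consider pairs of points with bounded positions, whose times are separated by a fixed amount and lie in a compact subset of an open interval. Whp none of their passage times changes when all grains centered outside that time interval are discarded.

This remains true if two grains of bounded weight are first added at times in the interval. Indeed, a new geodesic can then be chosen with original cost at most $T_\infty+O(r)$, so Lemma 4 applies to it.

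Given $H$, call a grain *heavy* if its weight exceeds $H$. A *chain* from $x$ to $y$ is a sequence $G_1,\dots,G_k$ of distinct heavy grains. Its cost is

$$\sum_{i=0}^kT_{Hr}(G_i,G_{i+1}),\qquad G_0=\{x\},\quad G_{k+1}=\{y\},$$

where distances between sets are infima. The least cost of a chain is $T_\infty(x,y)$. Each chain is traced by a path consisting of $T_{Hr}$-geodesics, called *links*, joined through the centers of its grains. A chain is *irreducible* if no deletion of grains lowers its cost.

**LEMMA 5.** *For $Q\ge1$ there are $J$ and $H_0$, depending only on $Q,d,\vartheta$, with the following property. For $H\ge H_0$ and $\rho=H^{Q+1}$, there is an event $\mathcal R(H,Q)\subset\mathcal C(\rho)$ with $\bar{\mathrm P}(\mathcal R(H,Q)^c)\le H^{-Q}$ on which:*

(i) *$|T_{Hr}(x,y)/\mu_r-|x-y||\le H^2r$ for all $x,y\in Z(r,8\rho)$ with $|x-y|\le10\ell$.*

(ii) *Let $x,y\in Z(r,\rho)$ have time difference in $[1,\rho^{1/5}]$. Every irreducible chain from $x$ to $y$ of cost at most $T_\infty(x,y)+\mu_r\rho r$ has fewer than $J$ grains centered in any time interval of length $8$. The same bound holds for the heavy grains met by any geodesic from $x$ to $y$.*

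*Proof.* Part (i) follows from (17).

Whp the centers of the heavy grains in $Z(r,8\rho)$ have first coordinates at least $b$ apart. Since $b/r\to\infty$, Lemma 4 and (19) then show that the grains of a chain in (ii) are disjoint and ordered by time. They also show that a geodesic visits its heavy grains one after another. These grains form an optimal chain, which is irreducible.

Suppose that $J$ consecutive grains of an irreducible chain lie in a time interval of length $8$. Rank the $J-2$ inner ones by weight. For an inner grain of weight $w$, take on each side the nearest grain that either has higher rank or is one of the two end grains. Deleting everything between these two grains does not lower the cost. By (i), the three centers therefore have excess at most $J(w+H^2)r$.

For each ranking, integrate out the inner grains from the lightest to the heaviest. By (9) and (3), each contributes a factor at most $CJ^{m/2}H^{m-d}=CJ^{m/2}/H$. The expected number of such $J$-tuples is thus at most

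$$C\rho^{2d}J!\,(CJ^{m/2}/H)^{J-2}.$$

Choose $J$ large, and then $H_0$ large. □

### 5.5. Proof of Theorem 1

Take $a=0$. Both tightness statements follow from Lemma 4 and (16).

Suppose that there is a grain with time in $[1/3,2/3]$, position $x$ and weight $w>1$. Join $0$ and $\ell e_1$ to their nearest points on this grain by $T_r$-geodesics. The metric $T_r$ is independent of the grain. By Lemma 3, (16) and isotropy, with conditional probability at least $3/4$,

$$\mathcal L^{(r)}(0,0;1,0)\ge w-3|x|^2-C'. \tag{20}$$

A grain with $|x|\le\sqrt u/3$ and $w\in(3u,4u]$ exists with limiting probability at least $cu^{m/2-\alpha}$. This proves (i).

For (ii), consider the event that every path from $0$ to $\ell e_1$ within distance $ub$ of the axis costs at least $\mu(\ell-C'r)$. For large $C'$ it has probability at least $3/4$, by tightness. It depends only on the grains that meet this tube.

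With probability bounded away from zero, there is a grain as above with $2u\le|x|\le3u$ and $w\in(w_0,2w_0]$, where $w_0=27u^2+2C'$. Such grains miss the tube. With conditional probability at least $1/2$, both the preceding event and (20) hold. In that case every geodesic leaves the tube. □

### 5.6. Every geodesic can be made to sample a given pattern

Take two cutoffs $a,a'$ as in Section 5.4. Let $S$ and $S'$ be the two corresponding metrics $T_\infty/\mu_\infty$, and put $D=S'-S$. If $z_0,\dots,z_k$ lie in this order on an $S$-geodesic, the triangle inequality for $S'$ gives

$$D(z_0,z_k)\le\sum_{i=1}^kD(z_{i-1},z_i). \tag{21}$$

Along an $S'$-geodesic the reverse inequality holds.

Let $\beta=\beta(r)$ be any real number. Call two grains with centers $c,c'$ a *favorable pair* if $D(c,c')\le\beta|c-c'|$.

Let $H$ be an integer, and put $N=H^{100d}$ and $\tau=H^{-2}$. Let $U_1$ and $U_2$ be the sets of possible grains with weight in $(H^3,2H^3]$, position in $[-\tau,\tau]^m$, and time in $[\tau,2\tau]$ and $[3\tau,4\tau]$, respectively. Since $\alpha\le2d$, each of these sets has intensity at least $cH^{-8d}$.

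**LEMMA 6.** *Let $H$ exceed a universal constant. Add to the configuration two independent grains, drawn from the normalized intensities on $U_1$ and $U_2$. Suppose that they form a favorable pair with probability at least $1/2$. Then the following holds for the original configuration, outside an event with $\bar{\mathrm P}\le C/N$.*

*Any two points with times $0$ and $N$ and positions in $[-N^2,N^2]^m$ are joined by an $S$-geodesic through the centers of a favorable pair whose times differ by at least $\tau/2$.*

*Proof.* Put $Q=600d$ and $\rho=H^{Q+1}$. Chains refer to the cutoff $a$, and we measure their costs in units of $\mu_rr$.

The intervals $[i,i+1)$, $0\le i<N$, are called *windows*. A grain is *special* if its weight lies in $(H^3,2H^3]$, its center lies in $Z(r,8\rho)$, and its time lies in $[0,N)$. Two special grains form a *marked pair* if:

- their times lie in the same interval $[i+1/8,i+7/8]$ and differ by at least $\tau/2$;
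- they are favorable when all grains centered outside that window are discarded.

By locality, whp all marked pairs are favorable.

The *penalty* of a chain is the number of windows in which it contains a marked pair. For given endpoints, let $F\in[0,N]$ be the least value of cost plus penalty, minus the least cost. If $F>0$, every chain of least cost contains a marked pair. So it suffices to show that $F>0$ for all endpoints.

Call a minimizer of cost plus penalty a *penalized chain*. Deleting grains from a chain cannot increase its penalty. Penalized chains are therefore irreducible, and Lemma 5 applies to them.

*Step 1: there are places to insert marked pairs.* A *trial segment* joins two points with times $j\tau$ and $(j+5H)\tau$ in some interval $[i+1/4,i+3/4]$, where $j\in\mathbb Z$. The positions of these points lie in $\tau\mathbb Z^m\cap[-5\rho,5\rho]^m$.

Along each trial segment, place $H$ rigid images of $(U_1,U_2)$ at spacing $5\tau\ell$, with the first axis mapped onto the segment. Call an image *rich* if at least a quarter of its pairs, by intensity, would be marked when added to the configuration.

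By isotropy and locality, each image is rich with probability at least $1/3-o(1)$. By locality again, the $H$ events are asymptotically independent. There are at most $H^C$ trial segments. So all of them have a rich image, outside an event with $\bar{\mathrm P}\le H^C(2/3)^H$.

Let $\Omega$ be the event that this holds, that $\mathcal R(H,Q)$ occurs, and that no heavy grain centered in $Z(r,8\rho)$ has time within $\eta=\rho^{-d}$ of $0$ or $N$. Then $\bar{\mathrm P}(\Omega^c)\le1/N$.

*Step 2: insertion.* Fix the endpoints, a configuration in $\Omega$, and a penalized chain. By Lemma 5, each window contains the time interval of a trial segment at distance at least $\tau$ from the times of the chain's grains. Let $z,z'$ be the first points of the chain's path at the two ends of this interval. By (19) they lie on one link.

Round $z,z'$ to obtain a trial segment. Take a rich image along it, and add a pair of grains from that image which becomes marked. Let $w,w'$ be their weights. Their positions are within $C\tau$ of $[z,z']$, so the polygon from $z$ to $z'$ through their centers has length at most $|z-z'|+C\tau r$. By Lemma 5(i), inserting both grains into the chain lowers its cost by at least $w+w'-4H^2-1$.

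Conversely, deleting a grain of weight $w$ from any chain raises the cost by at most $w+H^2$. Adding the pair affects markings in only one window, so it changes any penalty by at most one. Since $w,w'>H^3>5H^2+3$, every penalized chain of the new configuration contains both added grains.

Let $Y$ be the number of marked pairs that belong to every penalized chain. Let $\mathcal F$ be generated by the grains that are not special. The Mecke formula gives

$$\mathrm E(Y\mid\mathcal F)\ge cNH^{-16d}\,\mathrm P(\Omega\mid\mathcal F)=cN^{0.84}\,\mathrm P(\Omega\mid\mathcal F). \tag{22}$$

*Step 3: concentration.* Let $\Omega'=\mathcal R(H,5d(Q+1))$, and let $J'$ be its constant from Lemma 5. The penalty of a penalized chain is at most $F$. Hence $Y\le J'^2F$ on $\Omega'$.

We always have $Y\le W^2$, where $W$ is the number of special grains. This is a Poisson variable with mean at most $C\rho^d$. By the Cauchy–Schwarz inequality, $\mathrm E(W^2;\Omega'^c)\le1/N$ for large $r$. So, outside an $\mathcal F$-measurable event of probability $C/N$ that does not depend on the endpoints,

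$$\mathrm P(\Omega\mid\mathcal F)\ge1/2,\qquad\mathrm E(W^21_{\Omega'^c}\mid\mathcal F)\le1.$$

When these inequalities hold, (22) gives $\mathrm E(F1_{\Omega'}\mid\mathcal F)\ge2N^{0.8}$. Since $F\le N$, it follows that

$$\mathrm P(F\ge N^{0.8},\ \Omega'\mid\mathcal F)\ge N^{-0.2}.$$

Suppose that two configurations in $\Omega'$ differ only in the special grains of $k$ windows. Delete the special grains of those windows from a minimizing chain of either configuration. The result is a chain for the other configuration. Each of the two minima defining $F$ therefore differs by at most $(3H^3J'+1)k$, and the values of $F$ differ by at most $H^4k$.

Apply (4) conditionally on $\mathcal F$, with the windows as coordinates. This gives

$$\mathrm P(F\le N^{0.8}/2,\ \Omega'\mid\mathcal F)\le N^{0.2}e^{-\sqrt N}.$$

*Step 4: all endpoints.* Take a union bound over the at most $H^C$ endpoint pairs with positions in $\eta^2\mathbb Z^m$. Outside an event with $\bar{\mathrm P}\le C/N$, the event $\Omega$ occurs and $F>N^{0.8}/2$ for all these pairs.

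On $\Omega$, we can move an endpoint by $C\eta^2$ in position by rerouting its link over a time interval of length $\eta/2$. The Euclidean distance changes by at most $C\rho\eta r\le r$. By Lemma 5(i), each minimum changes by at most $2H^2+1$. Hence moving both endpoints changes $F$ by at most $10H^2$, and $F>0$ for all endpoints. □

### 5.7. The small grains are forgotten

A *test pair* at scale $r$ is a pair of points in the *test box* $[0,6\ell]\times[-b,b]^m$ whose times differ by at least one.

**LEMMA 7.** *There are $M,N>1$ and $\varepsilon\in(0,1/2)$, depending only on $d$, with the following property. Let $\chi>2/3$, let $a,a'\le r/(8N)$, and put $r_k=M^kr$. For all $k\ge0$ and $u\ge1$,*
$$\bar{\mathrm P}\Big(\sup|D(x,y)|>C'u\big((1-\varepsilon)M^{1/\chi-1}\big)^kr_k\Big)\le1/u,$$
*where the supremum is over the test pairs at scale $r_k$.*

*Proof.* Since $\vartheta=1/2$, universal constants depend only on $d$. Put $p=5d$. We shall choose universal constants $q,M,N,\varepsilon$, in this order. Write

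$$u_j=M^{pj/q},\qquad\Delta(x,y)=\frac{\ell(r)}r\,\frac{D(x,y)}{|x-y|}.$$

It suffices to prove the bound along some subsequence of any given sequence $r\to\infty$. We shall pass to a subsequence once for each $k$, and then diagonalize.

*Step 1: a first bound.* Work on $\mathcal R(H,4q+1)$ at scale $r_k$ for both cutoffs. The two media have the same heavy grains, and an optimal chain for a test pair has at most $J$ links. Use the optimal chain of each medium in the other. By Lemma 5(i) and (16), this gives $|D|\le C'H^2r_k$. Taking $H=H_0u^{1/4}$, we find a model-dependent constant $A$ such that

$$\bar{\mathrm P}\big(\sup|\Delta|>A\sqrt u\,M^{k(1-1/\chi)}\big)\le u^{-q},\qquad u\ge1. \tag{23}$$

Here and in (24), the supremum is over test pairs at scale $r_k$.

We construct deterministic intervals $I_k$ of length $|I_k|=(1-\varepsilon)^kA/\varepsilon$ such that

$$\bar{\mathrm P}\big(\sup\operatorname{dist}(\Delta,I_k)>u\varepsilon|I_k|\big)\le u^{-q},\qquad u\ge1. \tag{24}$$

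By (23), we may take $I_0$ centered at zero. Suppose that $I_0,\dots,I_{k-1}$ have been constructed.

*Step 2: averaging along geodesics.* Let $1\le j\le k$, $n=M^j$ and $I=I_{k-j}$. In this step, times and positions refer to scale $r_{k-j}$. A *piece* of a geodesic is a pair of its points whose times differ by an amount in $[2,4]$.

We claim that the following holds outside an event with $\bar{\mathrm P}\le n^{-4p}$. Take any test pair $(x,y)$ at scale $r_k$, any $S$- or $S'$-geodesic joining it, and any family of its pieces with nonoverlapping time intervals. Then

$$\sum_{(z,z')}|z-z'|\operatorname{dist}(\Delta(z,z'),I)\le\tfrac12u_j\varepsilon|I|\,|x-y|. \tag{25}$$

Work on $\mathcal R(n,4p+1)$ at scale $r_k$ for both cutoffs. The heavy grains cut the geodesic into at most $J$ arcs, each of which is a $T_{nr_k}$-geodesic. By Lemma 5(i) and (8), each subarc of these stays within $Cn\,b(r_k)$ of its chord. By (3), this is at most $Cn^{9/4}$ in the present units.

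On each arc, join two points whose times are integers within distance $2$ of its ends, and round their positions to $\mathbb Z^m$. Ignore arcs that are too short for this. We call the resulting family of at most $J$ segments a *skeleton*. There are at most $n^C$ possible skeletons. This $C$, like the others in this step, does not depend on $q$.

Assign to each piece a time window $[i,i+6]$, $i\in\mathbb Z$, that contains it with margin at least $1/2$. For large $r$, the piece is a test pair in a rigid image of the test box. The axis of this image can be chosen through two points with times $i$ and $i+6$ and positions in $(4m)^{-1}\mathbb Z^m$. By isotropy, (24) at level $k-j$ applies to every such image.

At most $n^C$ images are needed altogether. Choose $q$ so large that $n^{C-q/2}\le n^{-4p-1}$. Outside an event with $\bar{\mathrm P}\le n^{-4p-1}$, every piece then satisfies

$$\operatorname{dist}(\Delta,I)\le\sqrt n\,\varepsilon|I|. \tag{26}$$

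Now fix a skeleton. Apart from at most $CJ$ exceptional windows, every piece lies near one of its segments. The pieces in each remaining window require at most $(Cn^{9/4})^{2m}\le n^{5m}$ images, and these images are determined by the skeleton. Call such a window *bad* if $\operatorname{dist}(\Delta,I)>n^{(p-1)/q}\varepsilon|I|$ for some test pair in one of its images.

By (24), a window is bad with $\bar{\mathrm P}\le n^{-4}$. There are at most $n^2$ windows. By locality, those with indices congruent modulo $8$ are asymptotically independent. Hence the event that at least $8J'$ windows are bad has $\bar{\mathrm P}\le n^{-2J'}$. For a large universal $J'$, the union of these events over all skeletons has $\bar{\mathrm P}\le n^{-4p-1}$.

Use (26) for the boundedly many pieces in bad or exceptional windows. The time difference of $x$ and $y$ is at least $n$. Therefore the left side of (25) is at most

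$$(1+o(1))\big(n^{(p-1)/q}+Cn^{-1/2}\big)\varepsilon|I|\,|x-y|.$$

Choosing $M$ large proves the claim. We also require $u_1\ge12$.

Cut an $S$-geodesic and an $S'$-geodesic entirely into pieces. In each case the lengths of the pieces add up to $(1+o(1))|x-y|$. Thus (21), its reverse, and (25) give

$$\operatorname{dist}(\Delta(x,y),I_{k-j})\le u_j\varepsilon|I_{k-j}|. \tag{27}$$

*Step 3: shrinking the interval.* Write $I_{k-1}=[i_-,i_+]$, and take $\beta=(i_-+i_+)r/(2\ell(r))$. We use Lemma 6 at the scale $r'$ defined by $\ell(r')=\ell(r_k)/(8N)$. By (3), $r'\ge r/(8N)\ge a,a'$.

The random pair in that lemma satisfies either $D\le\beta|c-c'|$ or $D\ge\beta|c-c'|$ with probability at least $1/2$. Pass to a subsequence along which the same alternative always holds. Exchanging the two media reverses all signs, so we may assume the first alternative.

At scale $r_k$, the time interval of a test pair contains some interval $[i/8,(i+1)/8]$ at distance at least $1/4$ from both ends. On the event of Step 2 with $j=1$, its geodesics have positions bounded by $4M^{4p+2}$. For large $N$, this is at most $N^2$ at scale $r'$.

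Apply Lemma 6 to each of the 48 possible intervals, and replace the corresponding portion of an $S$-geodesic. Outside a further event with $\bar{\mathrm P}\le C/N$, every test pair is then joined by an $S$-geodesic through a favorable pair. The centers of this pair satisfy $\Delta\le(i_-+i_+)/2$. They span at least a fraction $c_1=\tau/(100N)$ of $|x-y|$.

Cut the rest of this geodesic into pieces at scale $r_{k-1}$. By (21), (25) and (27),

$$i_--u_1\varepsilon|I_{k-1}|\le\Delta(x,y)\le i_++(u_1\varepsilon-c_1/2)|I_{k-1}|.$$

Choose $\varepsilon=c_1/(4u_1+2)$, and define

$$I_k=\big[\,i_--u_1\varepsilon|I_{k-1}|,\ \ i_+-(u_1+1)\varepsilon|I_{k-1}|\,\big].$$

This interval has the required length. Its Hausdorff distance from $I_{k-1}$ is at most $2u_1\varepsilon|I_{k-1}|$. For large $N$, all test pairs have $\Delta\in I_k$, outside an event with $\bar{\mathrm P}\le M^{-4p}+C/N\le M^{-2p}$. This proves (24) for $u\le u_1^2$.

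Next let $u_j^2\le u\le u_{j+1}^2$ with $1\le j\le k$. On the event of Step 2, (27) gives

$$\operatorname{dist}(\Delta,I_k)\le(u_j+2ju_1)\varepsilon|I_{k-j}|\le3j2^ju_j\varepsilon|I_k|\le u\varepsilon|I_k|.$$

The exceptional event has $\bar{\mathrm P}\le M^{-4pj}\le u^{-q}$.

Finally let $u\ge u_{k+1}^2$. We have $0\in I_0$ and $A=\varepsilon|I_0|$. So, outside the event in (23),

$$\operatorname{dist}(\Delta,I_k)\le(\sqrt u+2ku_1)\varepsilon|I_0|\le3k2^k\sqrt u\,\varepsilon|I_k|\le u\varepsilon|I_k|.$$

This completes the induction.

*Step 4: conclusion.* The intervals $I_k$ converge to a point, and all of $I_k$ lies within $(2u_1+1)|I_k|$ of that point. Comparing (23) and (24) with $u=4$, and letting $k\to\infty$, shows that the point is zero. Hence $\sup|\Delta|\le(2u_1+1+u)|I_k|$, outside an event with $\bar{\mathrm P}\le u^{-q}$. The lemma follows because $|x-y|\le7\ell(r_k)$ and $\ell(r_k)/\ell(r)\to M^{k/\chi}$. □

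### 5.8. Proofs of Theorem 2 and Proposition 1

We have $1/\chi-1=2d(\gamma-1)/(d+1)$. Choose $\gamma_0(d)>1$ so that $\gamma<\gamma_0(d)$ implies

$$\chi>2/3\qquad\text{and}\qquad(1-\varepsilon)M^{1/\chi-1}<1. \tag{28}$$

Fix $\delta\in(0,1)$ and use the cutoff $a=\delta r$. Let $\Phi_\delta^{(r)}$ be given by (5), with $T_\infty$ in place of $T$ and $1$ in place of $\mu$. Let $\mathcal L_\delta^{(r)}$ be the same expression with $\mu_\infty$ in place of $\mu$. Fix finitely many pairs $s<t$ and a compact set of positions.

*Convergence with a cutoff.* First keep only the grains centered in $Z(r,5\rho)$. They converge to the finitely many points of $\Pi$ in the corresponding box with weight above $\delta$. Almost surely, the times of these points are distinct and differ from the given times.

The passage time is the least sum of Euclidean gaps along a sequence of grains. A sequence whose times do not increase from $s$ to $t$ incurs an extra cost of order $\ell$. For the other sequences, use the expansion

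$$\big|\big((t-s)\ell,(y-x)b\big)\big|=(t-s)\ell+r\,\frac{|y-x|^2}{2(t-s)}+o(r).$$

The restricted version of $\Phi_\delta^{(r)}$ thus converges to the restricted version of (6).

By Lemma 4, the restriction changes nothing outside an event with $\bar{\mathrm P}\le C/\rho$. Letting $\rho\to\infty$ shows that $\mathcal L_\delta$ is finite and continuous in the positions. It also shows that $\Phi_\delta^{(r)}\to\mathcal L_\delta$ in distribution. This convergence is joint for finitely many values of $\delta$.

Since $\mu_a=1$, (16) shows that $(1/\mu_\infty-1)\ell/r$ is bounded. Along any subsequence on which it tends to a limit $c$, we have $\mathcal L_\delta^{(r)}\to\mathcal L_\delta-c(t-s)$.

Apply Lemma 4 and (16) at the scale whose length is $t\ell$. They show that the variables $t^{-\chi}(\mathcal L_\delta(0,0;t,0)-ct)$, $t\ge1$, are tight. Thus $c=c_\delta$ is the limit in probability of $\mathcal L_\delta(0,0;t,0)/t$. In particular, it does not depend on the subsequence.

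Because $\alpha\chi=1+m\xi$, the law of $\Pi$ is invariant under

$$(s,x,w)\mapsto(\theta s,\theta^\xi x,\theta^\chi w). \tag{29}$$

Therefore $c_\delta=c_{\alpha,d}\,\delta^{1-1/\chi}$. The constant $c_{\alpha,d}$ is positive, since $\mathcal L_1(0,0;n,0)$ dominates a sum of $n$ independent copies of a nonnegative variable that is not identically zero.

*Removing the cutoff.* For fixed $s<t$, let $r'$ satisfy $\ell(r')=(t-s)\ell/2$. The endpoint pairs under consideration are test pairs in boundedly many rigid images of the test box at scale $r'$. Apply Lemma 7 with cutoffs $0$ and $\delta r$, and with $r_k=r'$. As $\delta\to0$, we may let $k\to\infty$. By (28), for every $\eta>0$,

$$\lim_{\delta\to0}\bar{\mathrm P}\big(\sup|\mathcal L^{(r)}-\mathcal L_\delta^{(r)}|>\eta\big)=0. \tag{30}$$

Use (30) for two values of $\delta$, together with the joint convergence proved above. This shows that $\mathcal L_\delta-c_\delta(t-s)$ is Cauchy in probability in the supremum norm, which proves (i). Then (30) proves (ii).

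*Geodesics.* By (18), on $\mathcal C(\rho)$ any two points of $\Gamma_r$ satisfy $|x-x'|^2\le2\rho^2|s-s'|+o(1)$. The sets $\Gamma_r$ are therefore tight, and every subsequential limit is the graph of a continuous function $\pi$.

Any point of $\Gamma_r$ at time $t$ maximizes $y\mapsto\mathcal L^{(r)}(0,0;t,y)+\mathcal L^{(r)}(t,y;1,0)$. The maximum equals $\mathcal L^{(r)}(0,0;1,0)$. By (ii), the same statements hold for $\pi(t)$ and $\mathcal L$. For general endpoints, this argument proves the composition formula in Proposition 1.

The independence and invariance properties in Proposition 1 follow from (6) and (7). Here we use the independence of $\Pi$ over disjoint time intervals, and its invariance under translations, shears and (29). Part (iii) of the proposition follows from Theorem 1.

It remains to prove that the maximizer is unique. We use a tilting argument, as in [19]. By shear invariance and independence, the function

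$$f(y)=\mathcal L(0,0;t,y)+\mathcal L(t,y;1,0)$$

is a stationary process minus $|y|^2/(2t(1-t))$. So, for each $v$, the set of maximizers of $f(y)+v\cdot y$ has the law of a translate of the set of maximizers of $f$.

It follows that the convex function $v\mapsto\sup_y(f(y)+v\cdot y)$ is almost surely finite, and hence differentiable almost everywhere. Every maximizer is a subgradient of this function. By Fubini's theorem, the maximizer is almost surely unique for some fixed $v$, and therefore also for $v=0$. Taking rational $t$ identifies $\pi$ and proves (iii). □
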